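\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{On the spherical dimension of a set system of VC dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\cC{{\mathcal C}}
\def\eE{{\mathcal E}}
\def\fF{{\mathcal F}}
\def\mM{{\mathcal M}}
\def\RR{{\mathbb R}}
\def\sd{{\rm sd}}
\def\vc{{\rm vc}}
\def\sm{\smallsetminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\begin{document}
\maketitle

\begin{abstract}
Finite set systems of VC dimension two are shown to have arbitrarily large
spherical dimension, which answers a question of Chornomaz, Moran and
Waknine. It follows that in every dimension, halfspaces with a large enough
margin admit a disambiguation of VC dimension two. For a fixed margin, on
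the other hand, the VC dimension of every disambiguation is shown to tend
to infinity with the ambient dimension, which answers a question of Alon,
Hanneke, Holzman and Moran.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $\cC$ be a family of subsets of a set $V$. A set $U \subseteq V$ is
\emph{shattered} by $\cC$ if each of its subsets has the form $C \cap U$
with $C \in \cC$. The \emph{VC dimension} $\vc(\cC)$ is the supremum of the
cardinalities of the shattered sets. Suppose that $V$ is finite. A subset
$(U_1 \times \{+\}) \cup (U_2 \times \{-\})$ of $V \times \{+,-\}$ is
\emph{realized} by $C \in \cC$ if $U_1 \subseteq C$ and
$U_2 \cap C = \varnothing$. We write $A(\cC)$ for the simplicial complex of
those $\sigma \subseteq V \times \{+,-\}$ such that $\sigma$ and the set
$-\sigma$, obtained by reversing all signs, are each realized by some
member of $\cC$. The \emph{spherical dimension} $\sd(\cC)$, introduced by
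Chornomaz, Moran and Waknine \cite{CMW}, is the largest $n$ for which there
is a continuous map $\varphi: S^n \to A(\cC)$ with
$\varphi(-x) = -\varphi(x)$ for all $x$.

A shattered set of size $d$ spans the boundary of a cross-polytope in
$A(\cC)$, so that $\sd(\cC) \ge \vc(\cC) - 1$. The central question of
\cite{CMW} asks whether, conversely, the spherical dimension is bounded by
a function of the VC dimension. Our main result shows that it is not.

\begin{theorem} \label{thm:main}
For every positive integer $n$ there exists a family $\cC$ of subsets of a
finite set, closed under intersections, such that
\[ \vc(\cC) \le 2 \qquad \text{and} \qquad \sd(\cC) \ge n. \]
\end{theorem}

Families of VC dimension one have bounded spherical dimension \cite{CMW},
so the number two cannot be lowered. To the best of our knowledge, the
largest gap previously established was exponential; it comes from the dual
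VC dimension \cite{CCHMY, CMW}.

Much of the interest in this question stems from halfspaces with a margin.
Given $0 < \gamma < 1$, a \emph{disambiguation} of the halfspaces with
margin $\gamma$ on the unit sphere $S^n$ is a family $(C_w)_{w \in S^n}$ of
subsets of $S^n$ such that
\begin{equation} \label{eq:disamb}
  \langle w, x \rangle \ge \gamma \ \Rightarrow \ x \in C_w, \qquad
  \langle w, x \rangle \le -\gamma \ \Rightarrow \ x \notin C_w.
\end{equation}
Let $v(n, \gamma)$ be the least VC dimension of such a family. Hemispheres
give $v(n, \gamma) \le n+1$. Halfspaces with a margin can be learned from a
number of examples which does not depend on $n$, and Alon, Hanneke, Holzman
and Moran \cite{AHHM} asked whether this is accounted for by a
disambiguation whose VC dimension does not depend on $n$ either. The
Borsuk--Ulam theorem has been used to show that disambiguations have
unbounded sign-rank \cite{HHM} and unbounded Littlestone dimension
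\cite{BHHLT}. The version of the problem in which $\gamma$ may approach $1$
as $n$ grows is equivalent to the question on spherical dimension
\cite{CMW}. The two versions turn out to have opposite answers.

\begin{theorem} \label{thm:margin}
\
\begin{itemize}
\item[{\rm (i)}] For every $n$ there exists $\gamma < 1$ such that
$v(n, \gamma) \le 2$.
\item[{\rm (ii)}] For every $0 < \gamma < 1$ there exists $c_\gamma > 0$
such that $v(n, \gamma) \ge c_\gamma (\log n / \log\log n)^2$ for all large
$n$.
\end{itemize}
\end{theorem}

Part (i) is deduced from Theorem \ref{thm:main}, while part (ii) is proved
by a separate counting argument.

A family of subsets of a finite set is called \emph{extremal} (or
\emph{ample}) if it has exactly as many members as shattered sets. One
approach to the sample compression conjecture has been to enlarge a given
family to an extremal one of comparable VC dimension. Chase, Chornomaz,
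Hanneke, Moran and Yehudayoff \cite{CCHMY} showed that an exponential
increase may be necessary. In fact, no function of the VC dimension
suffices.

\begin{corollary} \label{cor:ample}
For every $d$ there exists an intersection-closed family of VC dimension at
most two, on a finite set, which is contained in no extremal family of VC
dimension at most $d$.
\end{corollary}

We note that this conflicts with the assertion in \cite{RR} that
intersection-closed families can be so enlarged with only a linear increase
in VC dimension.

The \emph{comatching number} of a family $\fF$ is the largest $k$ for which
there are points $v_1,\dots,v_k$ and sets $F_1,\dots,F_k \in \fF$ with
$v_i \in F_j \Leftrightarrow i \ne j$. Pohoata, Yang and Zhang \cite{PYZ}
proved a colorful Helly theorem in terms of this number and raised the
question whether it controls the homology of the nerve. The first step of
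our construction already gives a negative answer.

\begin{corollary} \label{cor:leray}
For every $n \ge 0$ there exists a finite family of comatching number at
most two whose nerve has nonzero reduced homology in degree $n$ over every
field.
\end{corollary}

One step in the proof of Theorem \ref{thm:main} has a parallel in the work
of Athanasiadis \cite{Ath} on cubical and other lower Eulerian posets. The
key step there is the surjectivity of the natural map $\rho_x$ from the
homology of a poset to that of the part lying above an atom $x$, a form of
the Buchsbaum* property of \cite{AW}. In \cite{Ath} this serves to compare
Betti numbers. Here it serves to kill homology, since it says that every
cycle in the link of $x$ bounds in the complement of $x$. We realize a
given complex as a vertex link in a cubical complex for which $\rho_x$ is
surjective, and attach to it two copies of the complement of that vertex.

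Section \ref{sec:pre} fixes terminology. The cubical complexes just
mentioned are studied in Section \ref{sec:mirror}, where Corollary
\ref{cor:leray} is also derived. Section \ref{sec:proof} contains the proof
of Theorem \ref{thm:main}, and Section \ref{sec:app} those of Theorem
\ref{thm:margin} and Corollary \ref{cor:ample}.

\section{Preliminaries}
\label{sec:pre}

Our references for topological combinatorics are \cite{Bj} and \cite{Ma}.
We use the same symbol for a simplicial complex and its geometric
realization. Homology is reduced and has integer coefficients, unless
others are specified.

\subsection{Triangle-free families}

A \emph{triangle} in a family $\fF$ of subsets of $V$ consists of points
$v_1, v_2, v_3 \in V$ and sets $F_1, F_2, F_3 \in \fF$ such that
$v_i \in F_j$ if and only if $i \ne j$. Thus $\fF$ is \emph{triangle-free}
exactly when its comatching number is at most two.

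\begin{lemma} \label{lem:closure}
Let $\fF$ be triangle-free and let $\cC$ consist of $\varnothing$, $V$ and
all intersections of members of $\fF$. Then $\vc(\cC) \le 2$.
\end{lemma}

\begin{proof}
Suppose that $\cC$ shatters the three-element set $\{v_1, v_2, v_3\}$. For
each $j$, some member of $\cC$ omits $v_j$ and contains the other two
points. That member is an intersection of sets of $\fF$, one of which, say
$F_j$, omits $v_j$. This produces a triangle in $\fF$.
\end{proof}

For finite $V$, we write $K(\fF)$ for the simplicial complex of all subsets
of members of $\fF$. We call $\fF$ \emph{antipodal} if $V$ is finite and
nonempty, $\fF$ covers $V$, and an involution $\tau$ of $V$ is given such
that
\begin{equation} \label{eq:antipodal}
  \tau(F) \in \fF \qquad \text{and} \qquad F \cap \tau(F) = \varnothing
\end{equation}
for every $F \in \fF$. In that case $\tau$ acts simplicially on $K(\fF)$.

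\subsection{Order complexes}

The order complex of a finite poset $Q$ is denoted by $\Delta(Q)$; its
simplices are oriented by listing their elements in increasing order. If
$P(K)$ is the poset of nonempty faces of a simplicial complex $K$, then
$\Delta(P(K))$ is the barycentric subdivision of $K$. Two order-preserving
maps $f, f': Q \to Q'$ with $f(x) \le f'(x)$ for all $x$ induce homotopic
maps of order complexes \cite[Section 10]{Bj}.

Let $x$ be a minimal element of $Q$. Then $\Delta(Q)$ is the union of
$\Delta(Q \sm \{x\})$ and the cone $\Delta(Q_{\ge x})$, which intersect in
$\Delta(Q_{>x})$. Hence there is an exact Mayer--Vietoris sequence
\begin{equation} \label{eq:MV}
  \widetilde{H}_{j+1} (\Delta(Q)) \ \xrightarrow{\ \rho_x \ } \
  \widetilde{H}_j (\Delta(Q_{>x})) \ \longrightarrow \
  \widetilde{H}_j (\Delta(Q \sm \{x\})),
\end{equation}
whose second map is induced by inclusion. Up to sign, $\rho_x$ is computed
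by keeping those simplices of a cycle which contain $x$ and erasing $x$
from each of them; see \cite[Section 3]{Ath}.

\section{Mirror complexes}
\label{sec:mirror}

In this section $\fF$ is a family of subsets which covers a nonempty finite
set $V$, and $K = K(\fF)$. We regard $2^V$ as the vertex set of the cube
$[0,1]^V$ and write $o$ for the vertex $\varnothing$. For
$g, \sigma \subseteq V$, the set
\[ C(g, \sigma) \ = \ \{ h \subseteq V : h \sm \sigma = g \sm \sigma \} \]
is the vertex set of the face through $g$ whose directions are the elements
of $\sigma$. We set
\[ Q \ = \ \{ C(g, \sigma) : g \subseteq V, \ \sigma \in K \}, \qquad
   \mM(\fF) \ = \ \{ C(g, F) : g \subseteq V, \ F \in \fF \}. \]
Ordered by inclusion, $Q$ is the poset of nonempty faces of a cubical
complex, the \emph{mirror complex} of $K$. We identify its minimal elements
$C(g, \varnothing)$ with the vertices $g$. For each $g$, the map
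$\sigma \mapsto C(g, \sigma)$ is an isomorphism from $P(K)$ to $Q_{>g}$.

This construction and the alternating sum in the next proof are classical;
see \cite{BBC, Da}. Reflection constructions have been iterated in
\cite{JS, Os} to produce high-dimensional homology in flag complexes
without induced four-cycles.

\begin{proposition} \label{prop:surj}
The map $\rho_o: \widetilde{H}_{j+1} (\Delta(Q)) \to \widetilde{H}_j
(\Delta(Q_{>o}))$ is surjective for every $j \ge 0$, with any coefficients.
Consequently, the inclusion of $\Delta(Q_{>o})$ in $\Delta(Q \sm \{o\})$
induces the zero map in homology.
\end{proposition}

\begin{proof}
Let $z$ be a reduced $j$-cycle of $\Delta(P(K))$. For $g \subseteq V$, let
$z_g$ be the corresponding cycle of $\Delta(Q_{>g})$ and let $g * z_g$ be
the cone over it with apex $g$, whose boundary is $z_g$. We claim that
\begin{equation} \label{eq:alt}
  \sum_{g \subseteq V} \, (-1)^{|g|} \, z_g \ = \ 0.
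\end{equation}
Indeed, consider a simplex $\sigma_0 \subset \cdots \subset \sigma_j$ of
$\Delta(P(K))$ and pick $v \in \sigma_0$. If $g$ and $g'$ differ exactly in
the element $v$, then $C(g, \sigma_i) = C(g', \sigma_i)$ for all $i$, while
$(-1)^{|g|} = -(-1)^{|g'|}$. So the contributions of this simplex to
(\ref{eq:alt}) cancel in pairs.

It follows that $\sum_g (-1)^{|g|} \, g * z_g$ is a cycle of $\Delta(Q)$.
Its simplices containing $o$ are those of $o * z_o$, and so $\rho_o$ takes
its class to that of $\pm z_o$. The second statement follows from
(\ref{eq:MV}).
\end{proof}

\begin{proposition} \label{prop:median}
If $\fF$ is triangle-free, then so is $\mM(\fF)$.
\end{proposition}

\begin{proof}
Suppose that $g_1, g_2, g_3 \in 2^V$ and $C_1, C_2, C_3 \in \mM(\fF)$ form
a triangle. Let $m$ be the set of elements of $V$ which belong to at least
two of $g_1, g_2, g_3$. For $\{i, j, k\} = \{1, 2, 3\}$ we have
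$g_j, g_k \in C_i$ and $g_j \cap g_k \subseteq m \subseteq g_j \cup g_k$,
so that $m \in C_i$. Hence $C_i = C(m, F_i)$ for some $F_i \in \fF$. Since
$g_i \notin C_i$, the sets $g_i$ and $m$ differ in some element
$v_i \notin F_i$. For $j \ne i$ we have $g_i \in C(m, F_j)$, and therefore
$v_i \in F_j$. Thus $v_1, v_2, v_3$ and $F_1, F_2, F_3$ form a triangle in
$\fF$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:leray}]
The members of $\mM(\fF)$ give a cover of $K(\mM(\fF))$ by simplices and a
cover of the mirror complex by cubes. These covers have the same nerve, and
all their nonempty intersections are contractible. By the nerve theorem
\cite[Section 10]{Bj}, that nerve is homotopy equivalent both to
$K(\mM(\fF))$ and to $\Delta(Q)$. By Proposition \ref{prop:surj}, if
$K(\fF)$ has nonzero homology in degree $j$ over a field, then these spaces
have nonzero homology in degree $j+1$ over that field. Starting from two
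disjoint singletons and applying the operation $\mM$ a total of $n$ times,
we obtain a family with the required homology. It is triangle-free by
Proposition \ref{prop:median}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

High-dimensional homology alone does not provide maps from spheres. We will
obtain these by killing all homology, one step at a time, while keeping a
free involution.

\begin{lemma} \label{lem:double}
Let $\fF$ be a triangle-free antipodal family on $V$. There exists a
triangle-free antipodal family $\fF'$ on a set $V' \supseteq V$, whose
involution extends that of $V$, such that $K(\fF) \subseteq K(\fF')$ and
this inclusion induces the zero map in homology.
\end{lemma}

\begin{proof}
We keep the notation of Section \ref{sec:mirror}. For $s \in \{+,-\}$ let
$W^s = (2^V \sm \{o\}) \times \{s\}$, and let $V'$ be the disjoint union of
$V$, $W^+$ and $W^-$. Define $\pi: V' \to 2^V \sm \{o\}$ by
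$\pi(v) = \{v\}$ for $v \in V$ and $\pi(g, s) = g$. The family $\fF'$ has
two kinds of members:
\begin{itemize}
\item[(a)] the sets $\pi^{-1}(C)$, where $C \in \mM(\fF)$ and $o \in C$;
\item[(b)] the sets $C \times \{s\}$, where $C \in \mM(\fF)$, $o \notin C$
and $s \in \{+,-\}$.
\end{itemize}
These sets cover $V'$. The cubes in (a) are the sets $2^F$ with
$F \in \fF$, and $F \subseteq \pi^{-1}(2^F)$. Hence $K = K(\fF)$ is a
subcomplex of $K' = K(\fF')$.

We extend the involution by setting $\tau(g, s) = (\tau(g), -s)$. It
permutes the members of each kind. A member of kind (b) lies in one of
$W^+$, $W^-$ and its image lies in the other. The member $\pi^{-1}(2^F)$
has image $\pi^{-1}(2^{\tau(F)})$, and these two sets are disjoint because
$2^F \cap 2^{\tau(F)} = \{o\}$. Thus $\fF'$ is antipodal.

Suppose next that $p_1, p_2, p_3 \in V'$ and $B_1, B_2, B_3 \in \fF'$ form
a triangle. Let $g_i = \pi(p_i)$ and let $C_i \in \mM(\fF)$ be the cube
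from which $B_i$ arises. Then $g_i \in C_j$ for $i \ne j$. By Proposition
\ref{prop:median} we must have $g_i \in C_i$ for some $i$, say for $i = 1$.
Since $p_1 \notin B_1$, it follows that $B_1 = C_1 \times \{s\}$ is of kind
(b) and that $p_1 \notin W^s$. On the other hand, $p_2$ and $p_3$ belong to
$B_1 \subseteq W^s$. So each of $B_2$ and $B_3$ contains a point of $W^s$
and a point outside $W^s$, and is therefore of kind (a). This gives
$o \in C_2 \cap C_3$, as well as $g_2 \notin C_2$ and $g_3 \notin C_3$.
Since $o \notin C_1$, the points $o, g_2, g_3$ and the cubes
$C_1, C_2, C_3$ form a triangle, contrary to Proposition \ref{prop:median}.
Thus $\fF'$ is triangle-free.

Finally, the assignment $C \mapsto (C \sm \{o\}) \times \{+\}$ defines an
order-preserving map from $Q \sm \{o\}$ to $P(K')$. Let $f$ be the
composition
\[ P(K) \ \cong \ Q_{>o} \ \subseteq \ Q \sm \{o\} \ \longrightarrow \
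   P(K'), \]
so that $f(\sigma) = (2^\sigma \sm \{o\}) \times \{+\}$. By Proposition
\ref{prop:surj}, $f$ induces the zero map in homology. If
$\sigma \subseteq F \in \fF$, then $\sigma \cup f(\sigma)$ is contained in
$\pi^{-1}(2^F)$ and so is a face of $K'$. The inclusions
$\sigma \subseteq \sigma \cup f(\sigma) \supseteq f(\sigma)$ now show that
$f$ is homotopic to the inclusion of $P(K)$ in $P(K')$, which completes the
proof.
\end{proof}

For an antipodal family $\fF$, we view the suspension $\Sigma K(\fF)$ as
the quotient of $K(\fF) \times [-1,1]$ in which each end is collapsed to a
point, and give it the involution $(p, t) \mapsto (\tau(p), -t)$. A
continuous map which commutes with given involutions is called
\emph{equivariant}.

\begin{lemma} \label{lem:susp}
Let $\fF$ be an antipodal family on $V$ and let $\cC \subseteq 2^V$ contain
$\fF \cup \{\varnothing, V\}$. Then there is an equivariant map
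$\Sigma K(\fF) \to A(\cC)$.
\end{lemma}

\begin{proof}
We think of the points of a simplicial complex as probability measures
supported on its faces. For a probability measure $p$ on $V$, let $p^+$ and
$p^-$ be its copies on $V \times \{+\}$ and $V \times \{-\}$. Let $u$ be
the uniform measure on $V$. For $p \in K(\fF)$, define $\psi(p, t)$ by
linear interpolation between the values
\[ \psi(p, 1) = u^+, \quad \psi(p, 1/2) = p^+, \quad
   \psi(p, -1/2) = \tau(p)^-, \quad \psi(p, -1) = u^-. \]
For $|t| \ge 1/2$, the measure $\psi(p, t)$ is supported on
$V \times \{+\}$ or on $V \times \{-\}$. Both are faces of $A(\cC)$, since
they are realized by $V$ and $\varnothing$, respectively. For
$|t| \le 1/2$, it is supported on
$(F \times \{+\}) \cup (\tau(F) \times \{-\})$, where $F \in \fF$ contains
the support of $p$. By (\ref{eq:antipodal}), this set is realized by $F$
and its negative is realized by $\tau(F)$. So $\psi$ defines a continuous
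map $\Sigma K(\fF) \to A(\cC)$. Reversing all signs in $\psi(p, t)$ gives
$\psi(\tau(p), -t)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\fF_0$ consist of two singletons, interchanged by $\tau$. Lemma
\ref{lem:double} produces triangle-free antipodal families
$\fF_0, \fF_1, \fF_2,\dots$ with compatible involutions, such that each of
the inclusions
\[ K(\fF_0) \ \subseteq \ K(\fF_1) \ \subseteq \ K(\fF_2) \ \subseteq \
   \cdots \]
is zero in homology. Let $K_\infty$ be the union of these complexes. A
reduced cycle of $K_\infty$ lies in some $K(\fF_k)$ and bounds in
$K(\fF_{k+1})$. Hence $K_\infty$ is acyclic over the integers, and in
particular connected. Its suspension is therefore a simply connected
acyclic CW complex, and all its homotopy groups vanish by the Hurewicz
theorem.

It follows by induction on $n$ that there is an equivariant map
$S^n \to \Sigma K_\infty$. Indeed, $S^0$ may be sent to the two suspension
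points. An equivariant map on the equator of $S^n$ is null-homotopic, so it
extends to the upper hemisphere, and then by symmetry to the lower one. By
compactness, the image of $S^n$ lies in $\Sigma K(\fF_k)$ for some $k$.

Let $\cC$ consist of the empty set, the ground set of $\fF_k$ and all
intersections of members of $\fF_k$. Then $\vc(\cC) \le 2$ by Lemma
\ref{lem:closure} and $\sd(\cC) \ge n$ by Lemma \ref{lem:susp}.
\end{proof}

\section{Applications}
\label{sec:app}

\subsection{Halfspaces with a margin}

The passage from spherical dimension to disambiguations is due to
\cite{CMW}. We give the short argument in order to keep track of the VC
dimension.

\begin{proof}[Proof of Theorem \ref{thm:margin} {\rm (i)}]
Take $\cC \subseteq 2^V$ as in Theorem \ref{thm:main} and an equivariant
map $\varphi: S^n \to A(\cC)$. Faces of $A(\cC)$ have at most $|V|$
elements. So for each $x \in S^n$ we may choose a vertex $(v_x, s_x)$ of
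mass at least $1/|V|$ in $\varphi(x)$. For each $w \in S^n$ we choose
$B_w \in \cC$ which realizes the support of $\varphi(w)$, and set
\[ C_w \ = \ \{ x \in S^n : B_w \text{ realizes } \{(v_x, s_x)\} \}. \]
By uniform continuity, there exists $\gamma < 1$ such that $(v_x, s_x)$ has
positive mass in $\varphi(w)$ whenever $\langle w, x \rangle \ge \gamma$.
In that case $x \in C_w$. If $\langle w, x \rangle \le -\gamma$, then
$(v_x, s_x)$ has positive mass in $\varphi(-w)$. Hence $(v_x, -s_x)$ has
positive mass in $\varphi(w)$, and $x \notin C_w$. Thus (\ref{eq:disamb})
holds.

For fixed $x$, whether $x \in C_w$ depends only on whether $v_x \in B_w$.
So if the sets $C_w$ shattered three points $x, y, z$, then $v_x, v_y, v_z$
would be distinct and shattered by $\cC$, which is impossible.
\end{proof}

We turn to part (ii). For a Borel set $E \subseteq \RR^m \times \RR^m$ and
$-1 < t < 1$, let $p_E(t)$ be the probability that $(x, y) \in E$, where
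$x$ and $y$ are jointly Gaussian standard vectors with cross-covariance
matrix $tI$. We say that such vectors have \emph{correlation} $t$. We write
$E_x = \{y : (x, y) \in E\}$. The Sauer--Shelah lemma \cite{Sa} implies
that a family of VC dimension at most $d \ge 1$ has at most $(eM/d)^d$
traces on any $M \ge d$ points. The following proof is a variant of the
double sampling argument of Vapnik and Chervonenkis \cite{VC}.

\begin{lemma} \label{lem:gauss}
For every $0 < r < 1$ there exists $\kappa > 0$, independent of $m$, with
the following property. If the family $(E_x)$ has VC dimension at most
$d \ge 1$, and $t, t' \in [-r, r]$ satisfy $|t - t'| \le \kappa/\sqrt{d}$,
then
\[ p_E(t') \ \ge \ \frac{p_E(t)^{2d+2}}{46 d}. \]
\end{lemma}

\begin{proof}
Fix $a$ with $r < a < 1$ and set $b = \sqrt{1 - a^2}$ and
$\kappa = b \sqrt{(1 - r^2/a^2)/2}$. We may assume that $q = p_E(t)$ is
positive. Let $M = \lceil 22d/q^2 \rceil \le 23d/q^2$ and take independent
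standard Gaussian vectors $z, \xi, w_1,\dots,w_M$ in $\RR^m$. For
$1 \le i \le M$ and for each subset $S \subseteq \{1,\dots,M\}$ of size
$2d$, put
\[ y_i \ = \ az + b w_i, \qquad
   x_S \ = \ \frac{t'}{a} \, z + \frac{t - t'}{b} \sum_{i \in S} w_i +
   \lambda \xi, \]
where $\lambda^2 = 1 - (t'/a)^2 - 2d(t - t')^2/b^2$. This number is
nonnegative by the choice of $\kappa$. All these vectors are standard
Gaussian. Distinct vectors $y_i$ have correlation $a^2$, and $x_S$ has
correlation $t$ with $y_i$ if $i \in S$ and correlation $t'$ otherwise. Let
$T_S = \{ i : (x_S, y_i) \in E \}$.

Comparing covariances shows that $(x_S, (y_i)_{i \in S})$ has the same
distribution as
\[ \Bigl( \xi, \, \bigl( t \xi + \sqrt{a^2 - t^2} \, z + b w_i
   \bigr)_{i \in S} \Bigr). \]
The last $2d$ vectors here are independent and identically distributed
given $\xi$ and $z$. By Jensen's inequality, $S \subseteq T_S$ holds with
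probability at least $q^{2d}$. Each $i \notin S$ belongs to $T_S$ with
probability $p_E(t')$, and hence
\begin{equation} \label{eq:trace}
  \Pr (T_S = S) \ \ge \ q^{2d} - M p_E(t').
\end{equation}
Every set $T_S$ is a trace of the family $(E_x)$ on the same points
$y_1,\dots,y_M$. So in each outcome, $T_S = S$ holds for at most $(eM/d)^d$
sets $S$. Summing (\ref{eq:trace}) over $S$ and using
$\binom{M}{2d} \ge (M/2d)^{2d}$, we get
\[ q^{2d} - M p_E(t') \ \le \ \Bigl( \frac{4ed}{M} \Bigr)^d \ \le \
   \frac{q^{2d}}{2}. \]
Thus $p_E(t') \ge q^{2d}/(2M) \ge q^{2d+2}/(46d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:margin} {\rm (ii)}]
Let $(C_w)$ satisfy (\ref{eq:disamb}) and have VC dimension at most
$d \ge 1$. Put $m = n+1$, $\eta = (1 - \gamma)/4$ and $r = 1 - \eta$.
Choose a Borel map $\theta: \RR^m \to S^n$ with finite image, such that
$\theta(x)$ is within distance $\eta$ of $x/\|x\|$ for $x \ne 0$. The set
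\[ E \ = \ \{ (x, y) : \theta(y) \in C_{\theta(x)} \} \]
is Borel, whether or not the sets $C_w$ are measurable, and the family
$(E_x)$ has VC dimension at most $d$.

Suppose that $x$ and $y$ have correlation $t = \pm r$. By Bernstein's
inequality, applied to $\|x\|^2$, $\|y\|^2$ and $\langle x, y \rangle$, the
inner product of $x/\|x\|$ and $y/\|y\|$ is within $\eta$ of $t$ except
with probability at most $6e^{-cn}$, where $c > 0$ depends only on
$\gamma$. Outside this exceptional event,
$\langle \theta(x), \theta(y) \rangle$ is within $3\eta$ of $t$. Since
$r - 3\eta = \gamma$, we obtain from (\ref{eq:disamb}) that for large $n$,
\begin{equation} \label{eq:ends}
  p_E(r) \ \ge \ e^{-1} \qquad \text{and} \qquad p_E(-r) \ \le \ 6e^{-cn}.
\end{equation}

Divide $[-r, r]$ into $k = \lceil 2\sqrt{d}/\kappa \rceil$ equal intervals,
with $\kappa$ as in Lemma \ref{lem:gauss}. Since
$2d + 2 + \log(46d) \le 8d$, that lemma shows that if $p_E \ge e^{-L}$ at
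one endpoint of such an interval, with $L \ge 1$, then $p_E \ge e^{-8dL}$
at the other. Therefore $p_E(-r) \ge \exp(-(8d)^k)$, and (\ref{eq:ends})
yields
\[ cn - \log 6 \ \le \ (8d)^k. \]
Hence $\log n \le c' \sqrt{d} \, \log(8d)$ for large $n$, where $c'$
depends only on $\gamma$. Either $d \ge (\log n)^2$, or else
$\log(8d) = O(\log\log n)$. In both cases the stated bound follows.
\end{proof}

Since the proof involves only finitely many points of $S^n$, it also
applies when (\ref{eq:disamb}) is required only on one finite sample at a
time, with a set $C_w$ which may depend on the sample.

\subsection{Extremal families}

The cubical complex $X(\eE)$ of a family $\eE \subseteq 2^V$ consists of
those faces of $[0,1]^V$ all of whose vertices belong to $\eE$. Clearly,
$\dim X(\eE) \le \vc(\eE)$. We use two known facts: the members of an
extremal family which lie in a given face of the cube form an extremal
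family \cite{BCDK}, and the cubical complex of a nonempty extremal family
is contractible \cite{CCMW}. The way they are combined with the
Borsuk--Ulam theorem below follows \cite{CCHMY, CMW}.

\begin{proof}[Proof of Corollary \ref{cor:ample}]
Take $\cC$ as in Theorem \ref{thm:main} with $n = 2d+1$, and suppose that
$\cC \subseteq \eE$, where $\eE$ is extremal and $\vc(\eE) \le d$. For a
nonempty face $\sigma$ of $A(\cC)$, let $X_\sigma$ be the cubical complex
of the family of those members of $\eE$ which realize $\sigma$. It is
nonempty and contractible, and it is disjoint from $X_{-\sigma}$.

Assign the complex $X_{\sigma_0}$ to the simplex
$\sigma_0 \subset \cdots \subset \sigma_j$ of the barycentric subdivision
of $A(\cC)$. This assignment preserves inclusions. By the carrier lemma
\cite[Section 10]{Bj}, there is a continuous map $f: A(\cC) \to X(\eE)$
which takes each simplex into the complex assigned to it. In particular,
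$f(p) \ne f(-p)$ for all $p$. Since $X(\eE)$ has dimension at most $d$, it
embeds in $\RR^{2d+1}$. Composing with an equivariant map
$S^{2d+1} \to A(\cC)$, we obtain a continuous map
$S^{2d+1} \to \RR^{2d+1}$ which identifies no pair of antipodal points.
This contradicts the Borsuk--Ulam theorem.
\end{proof}

The ground sets in Section \ref{sec:proof} grow by one exponentiation at
each step, and for fixed $\gamma$ a wide gap remains between Theorem
\ref{thm:margin} (ii) and the bound $v(n, \gamma) \le n+1$. We leave the
following question open.

\begin{question}
Does $v(n, \gamma)$ grow linearly in $n$ for every fixed $0 < \gamma < 1$?
\end{question}

\end{document}
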